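\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,cite,hyperref,appendix}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Res}{\operatorname*{Res}}

\title{Non-renormalizability of Einstein gravity\\ at every loop order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that four-dimensional pure Einstein gravity needs a new on-shell counterterm at every loop order $L\ge 2$. The leading ultraviolet logarithm of the four-graviton amplitude is obtained for all $L$ from a linear recursion, and the matrix of this recursion is proved to have strictly positive entries. For gravity minimally coupled to a massless scalar or to a Maxwell field, new counterterms are shown to be needed at infinitely many loop orders.
\end{abstract}

\section{Introduction}\label{sec:intro}

The ultraviolet behaviour of quantized general relativity (GR) has been studied for half a century. 't~Hooft and Veltman found that pure GR is finite on shell at one loop and that a scalar field destroys this property \cite{tHV}. Goroff and Sagnotti then found a two-loop divergence, cubic in the Riemann tensor, in the pure theory \cite{GS,vdV}. It is generally expected that new divergences keep appearing at higher orders. However, power counting only allows them and does not show that their coefficients are non-zero. In 1999 Deser described the situation as follows \cite{Deser}:
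\begin{quote}
``Of course, we will never strictly know whether the infinities stop after some finite loop number, but it is safe to say the theory is not viable [\dots]''
\end{quote}
The review by Latosh \cite{Latosh} likewise bases the failure of perturbative quantization of GR on the one- and two-loop counterterms and on dimensional analysis.

The low orders are now well understood. Bern et al.\ showed that the two-loop pole depends on evanescent operators, and that the physical quantity is the dependence of amplitudes on the renormalization scale $\mu$ \cite{Bern15}. This dependence was derived from four-dimensional unitarity cuts \cite{Bern17,DJP} and confirmed by the complete two-loop amplitudes \cite{Abreu}. The work closest to ours is that of Baratella, Fernandez, von Harling and Pomarol \cite{BFHP}. They expressed one-loop anomalous dimensions through infrared-regularized partial waves, and applied the formula to the running of $R^3$ and to its mixing into $R^4$. The one-loop formula of section \ref{sec:mixing} is an instance of theirs, and we do not claim it or its first steps as new.

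That leading logarithms in non-renormalizable theories obey recursions built from one-loop data is also known \cite{Weinberg79,Kazakov,BC,KPV}. In gravity, Solodukhin derived relations between higher and single poles \cite{Solodukhin}, and the leading logarithms of a scalar mass were recently computed through three loops \cite{MSVV}. A recursion may terminate, however. As far as we know, it has not been shown that pure GR needs counterterms at infinitely many orders.

The aim of this paper is to show that it needs one at every order $L\ge2$. Let $s,t,u$ be the Mandelstam variables, and put
\begin{align}
q=\tfrac12\,(s^2+t^2+u^2)~,\qquad r=stu~,\qquad \T=\frac{[12][34]}{\langle12\rangle\langle34\rangle}~.
\end{align}
The factor $\T^2$ is a permutation-invariant phase. We show that the infrared-subtracted $L$-loop amplitude of four positive-helicity gravitons is, at fixed angle,
\begin{align}\label{main}
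F^{(L)}_{++++}=-\frac{G^2\,\T^2}{4\,(L-1)!}\left(\frac{2G}{\pi}\ln\frac{\mu^2}{s}\right)^{L-1}Q_L+O\!\left(\ln^{L-2}\frac{\mu^2}{s}\right),
\end{align}
where $Q_L$ is given by an explicit recursion and satisfies
\begin{align}\label{main2}
Q_L=\sum_{2a+3b=L+1}p_{ab}\,q^a r^b~,\qquad p_{ab}>0\ \text{ for all integers } a,b\ge0 \text{ in the sum}.
\end{align}
This logarithm is independent of the gauge, of the field parametrization and of the subtraction scheme. It can be compensated only by a new coupling with $2L+2$ derivatives.

In section \ref{sec:RG} we state the published results that we use and reduce the problem to one-loop operator mixing. In section \ref{sec:mixing} we compute the mixing for any number of derivatives. In section \ref{sec:positivity} we prove that the mixing matrix is strictly positive, which is the main new step. In section \ref{sec:matter} we treat gravity with matter by a different argument. Section \ref{sec:conclusion} collects the results and their limits.

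We work around flat space with zero cosmological constant, signature $(+---)$, and dimensional regularization in $D=4-2\epsilon$. Amplitudes are defined by $S=1+iM$, and helicities refer to outgoing particles. A sum over $x$ runs over the three channels $x=s,t,u$. The symbol $[v^n]f$ denotes the coefficient of $v^n$ in the Taylor series of $f$. We write $V_k$ for the space of symmetric homogeneous polynomials of degree $k$ on the plane $s+t+u=0$. The monomials $q^ar^b$ with $2a+3b=k$ form a basis of $V_k$, so $V_k\neq0$ for all $k\ge2$.

\section{Renormalization group for gravity}\label{sec:RG}

We first fix what it means for a counterterm to be needed. Consider the general action
\begin{align}\label{action}
\mathcal{A}=-\frac{1}{16\pi G}\int d^4x\,\sqrt{-g}\,\Big[R+\sum_{w\ge2}G^w\,g_w\cdot\mathcal{O}_w\Big].
\end{align}
Here $\mathcal{O}_w$ is a basis of scalars with $2w+2$ derivatives, modulo total derivatives, four-dimensional identities and terms removable by field redefinitions. The finite-dimensional vector $g_w$ collects the dimensionless couplings, and we call $w$ their weight. There is no coupling of weight one \cite{tHV}. The basis can be chosen at least cubic in the curvature, so the propagator is that of GR \cite{Anselmi}. An $L$-loop diagram with insertions of weights $w_1,\dots,w_k$ contributes to the four-graviton amplitude at order $(Gs)^{w+1}$, where $w=L+w_1+\dots+w_k$ \cite{Donoghue}. We say that it has weight $w$.

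We take three published results as input.

First, the theory \eqref{action} is renormalizable as an effective theory: its divergences are removed by local covariant counterterms and field redefinitions \cite{GW,Barvinsky}. We use the usual subtraction in which evanescent operators, such as the Gauss--Bonnet term, have vanishing four-dimensional matrix elements and do not mix into physical operators \cite{DG,HN}. At two loops this amounts to using the single combination of couplings found in \cite{Abreu}. The constant $G$ does not run, and with $\ell=\ln(\mu^2/\mu_0^2)$ the other couplings obey
\begin{align}\label{RG}
\frac{dg_w}{d\ell}=\sum_{L=1}^{w}\beta_w^{(L)}(g)~.
\end{align}
The $L$-loop term $\beta^{(L)}_w$ is a polynomial in the couplings, homogeneous of weight $w-L$.

Second, gravity has no collinear divergences, and its soft divergences exponentiate \cite{Weinberg65,NS,ASS}. In the normalization of \cite{Abreu}, the hard amplitude
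\begin{align}\label{hard}
F=\lim_{\epsilon\to0}e^{-W}M~,\qquad W=-\frac{G}{\pi\epsilon^2}\sum_x x\left(\frac{-x}{\mu^2}\right)^{-\epsilon},
\end{align}
is finite. Both $M$ and $W$ depend only on bare parameters, so $F$ is independent of $\mu$ when the couplings obey \eqref{RG}. By the $L$-loop amplitude $F^{(L)}$ of GR we mean the part of $F$ of weight $L$ at $g(\mu)=0$.

Third, the one- and two-loop amplitudes of GR are
\begin{align}\label{input}
F^{(1)}_{++++}=-\frac{G^2}{15}\,\T^2q~,\qquad
F^{(2)}_{++++}=-\frac{G^3}{2\pi}\,\T^2r\,\ln\mu^2+(\mu\text{-independent terms})~.
\end{align}
These are equations (16) and (13) of \cite{Bern17} for two bosonic states, with the overall factor $i$ removed.

We now show that every solution of \eqref{RG} is a polynomial in $\ell$ of the form
\begin{align}\label{leading}
g_w(\ell)=a_w\,\frac{\ell^{\,w-1}}{(w-1)!}+O(\ell^{\,w-2})~,\qquad a_2=\beta_2^{(2)}~,\qquad a_{w+1}=\gamma_w\,a_w~.
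\end{align}
Here $\gamma_wg_w$ is the term of $\beta^{(1)}_{w+1}$ linear in $g_w$.

For $w=2$ the right-hand side of \eqref{RG} is the constant $\beta^{(2)}_2$, because there is no coupling of weight one. Let $w\ge3$, and assume \eqref{leading} for lower weights. A product of $k\ge1$ couplings of total weight $w-L$ then satisfies
\begin{align}\label{degree}
\deg_\ell\,(g_{w_1}\cdots g_{w_k})\le w-L-k~.
\end{align}
The terms without couplings are constant. The right-hand side of \eqref{RG} therefore has degree at most $w-2$, and only the term with $L=k=1$ can reach this degree. Integration gives \eqref{leading}.

The vectors $a_w$ do not depend on the initial values of the couplings. They do not depend on the scheme either. A finite renormalization adds to $g_w$ a polynomial in the lower couplings whose total weight is at most $w$. Each non-constant term in it has $L+k\ge2$, so by \eqref{degree} the polynomial has degree at most $w-2$ in $\ell$.

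The same estimate gives the criterion that we need. If $a_w\ne0$, then $g_w$ cannot be set to zero, or to any such polynomial in the lower couplings, for all $\mu$. In this case we say that a new counterterm is needed at $w$ loops.

Finally, $a_w$ can be read from the amplitude. Let $M_w[g_w]$ be the four-graviton tree amplitude with one insertion of weight $w$. Start from $g(\mu)=0$ and evaluate $F$ at the scale $\sqrt s$ instead. Its part of weight $w$ becomes $(Gs)^{w+1}$ times a polynomial in the couplings $g(\sqrt s)$, with coefficients that depend only on angles. By \eqref{degree}, only the tree term linear in $g_w$ can contain $\ln^{w-1}(s/\mu^2)$. Hence, for $L\ge2$,
\begin{align}\label{FL}
F^{(L)}=\frac{M_L[a_L]}{(L-1)!}\,\ln^{L-1}\frac{s}{\mu^2}+O\!\left(\ln^{L-2}\frac{s}{\mu^2}\right).
\end{align}

Thus it is enough to show that the tree amplitudes $M_L[a_L]$ never vanish. These are on-shell quantities, so they do not depend on the gauge or on the parametrization of the metric.

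\section{One-loop mixing of higher curvature operators}\label{sec:mixing}

The matrices $\gamma_w$ act on operators with any number of curvatures. We will see that their action on the all-plus four-graviton amplitude is closed and is described by one operator on polynomials.

We begin with the tree amplitudes, which have the known form \cite{BKZ}
\begin{align}\label{tree}
M_w[g_w](1^+,2^+,3^+,4^+)=\T^2\,h_w[g_w]~,\qquad h_w[g_w]\in V_{w+1}~.
\end{align}
For $w=2$ one has $h_2\propto r$ \cite{Bern17}. For $w\ge3$ there is no three-graviton amplitude, since a three-point amplitude of total helicity $\sigma$ has $|\sigma|\le6$ derivatives. So $M_w$ has no poles and is a polynomial of degree $2w+2$ in spinor products. The ratio $h_w=M_w/\T^2$ carries no helicity and is a symmetric rational function of $s,t,u$. In the centre-of-mass frame at fixed $s$, the spinor products are polynomials in $\cos(\theta/2)$ and $\sin(\theta/2)$, while $\T$ is independent of $\theta$. Hence $h_w$ can have a pole only at $s=0$, and by symmetry it has none.

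The independence of $F$ from $\mu$ and the two-loop result \eqref{input} give
\begin{align}\label{seed}
h_2[a_2]=\frac{G^3}{2\pi}\,r~.
\end{align}

Now consider the one-loop amplitude linear in $g_w$. Up to $O(\epsilon)$, a massless one-loop amplitude is a sum of scalar boxes, triangles and bubbles and of a finite $\mu$-independent rational term. The coefficients of the integrals are fixed by four-dimensional two-particle cuts \cite{BDDK}. We evaluate the cuts by the method of \cite{DN,Bern17,BFHP}.

Each cut is a product of two four-point trees, one from GR and the other equal to $M_w[g_w]$. Operators with a vanishing four-point tree therefore do not contribute. The only non-zero four-point tree of GR is
\begin{align}\label{GRtree}
M(1^+,2^+,3^-,4^-)=8\pi G\,\frac{[12]^4\langle34\rangle^4}{stu}~,
\end{align}
together with its permutations. Its total helicity is zero, so the other factor has the same total helicity as the loop amplitude. In particular, the all-plus loop amplitude involves only $h=h_w[g_w]$.

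Take the $s$-channel cut, with cut momenta $l_1,l_2$. Let $\mathbf n$, $\mathbf m$, $\mathbf n'$ be the directions of the initial, intermediate and final pairs in the centre-of-mass frame, and put $c=\mathbf n\cdot\mathbf m$. The invariants of the GR factor are $s$ and $t',u'=-s(1\mp c)/2$. The spinor factors combine into
\begin{align}
8\pi G\,\frac{[12]^4\langle l_1l_2\rangle^4}{s\,t'u'}\;\frac{[l_1l_2]^2[34]^2}{\langle l_1l_2\rangle^2\langle34\rangle^2}
=16\pi G\,s\,\T^2\left[\frac1{1-c}+\frac1{1+c}\right].
\end{align}
At fixed $s$ we regard $h$ as an even polynomial in the cosine of the scattering angle. The two terms in the bracket then contribute equally. The phase-space measure is $d\Omega_{\mathbf m}/(32\pi^2)$. There is a factor $1/2$ from the unitarity relation, a factor $1/2$ for identical particles, and a factor $2$ because the GR tree can stand on either side. Therefore
\begin{align}\label{cut}
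\frac{1}{2i}\operatorname{Disc}_sM^{\text{1-loop}}=\T^2\,\frac{Gs}{2\pi}\int d\Omega_{\mathbf m}\,\frac{h(\mathbf m\cdot\mathbf n')}{1-c}~.
\end{align}

Split the numerator into $h(\mathbf n\cdot\mathbf n')$ and a remainder. The first part is the cut of a scalar triangle, and its pole is $-Gs\,\T^2h/\epsilon$. The triangle is proportional to $(-s)^{-1-\epsilon}/\epsilon^2$, so the triangles of the three channels add up to $W\,\T^2h+O(\epsilon)$. This is exactly the infrared term removed in \eqref{hard}.

The remainder is integrable. For a Legendre polynomial $P_J$ the addition theorem gives
\begin{align}\label{harmonic}
\int d\Omega_{\mathbf m}\,\frac{P_J(\mathbf m\cdot\mathbf n')-P_J(\mathbf n\cdot\mathbf n')}{1-c}
&=2\pi P_J(\mathbf n\cdot\mathbf n')\int_{-1}^1dc\,\frac{P_J(c)-1}{1-c}\nonumber\\
&=-4\pi S_J\,P_J(\mathbf n\cdot\mathbf n')~,
\end{align}
where $S_J=1+\frac12+\dots+\frac1J$ and $S_0=0$ (see appendix \ref{app:H}). Define a linear operator $H$ on polynomials by $HP_J=S_JP_J$. Let $H_x$ denote its action on the scattering angle of channel $x$ at fixed $x$. The remainder in \eqref{cut} equals $-2Gs\,\T^2H_sh$. It contains no logarithms, so there are no boxes, and it is the cut of a bubble. We obtain
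\begin{align}\label{oneloop}
F^{\text{1-loop}}=-\frac{2G}{\pi}\,\T^2\sum_x\ln\!\left(\frac{\mu^2}{-x}\right)x\,H_xh+(\mu\text{-independent terms})~.
\end{align}

At weight $w+1$, the part of $dF/d\ell=0$ linear in $g_w$ has two terms: the explicit derivative of \eqref{oneloop} and the tree $M_{w+1}[\gamma_wg_w]$. It follows that
\begin{align}\label{K}
h_{w+1}[\gamma_wg_w]=-\frac{2G}{\pi}\,K\,h_w[g_w]~,\qquad K=-\left(sH_s+tH_t+uH_u\right).
\end{align}
The operator $K$ maps $V_k$ to $V_{k+1}$, since $H$ preserves parity and does not raise the degree. Equations \eqref{leading}, \eqref{FL}, \eqref{seed} and \eqref{K} give formula \eqref{main} with
\begin{align}\label{recursion}
Q_2=r~,\qquad Q_{L+1}=K\,Q_L~.
\end{align}

The sign and normalization can be checked against \eqref{input}. The two-loop all-plus amplitude has the cuts \eqref{cut} with $h=-G^2q/15$ \cite{Bern17}. Appendix \ref{app:low} gives $Kq=15r/4$. Then \eqref{oneloop} yields $-\frac{G^3}{2\pi}\T^2r\ln\mu^2$, as it should.

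The remaining helicity configurations are simpler. Suppose that $M_w[a_w]$ vanishes for all configurations of total helicity $\sigma$. Then all one-loop cuts of that total helicity vanish, and so does $M_{w+1}[a_{w+1}]$. For $(--++)$ the induction starts at $w=2$, where the $R^3$ tree vanishes \cite{Abreu}. For $(-+++)$ it starts at $w=3$. A polynomial of degree eight in spinor products contains sixteen spinors, and the helicities force these to be $\lambda_1^4\tilde\lambda_2^4\tilde\lambda_3^4\tilde\lambda_4^4$. Every contraction then vanishes because $\langle11\rangle=0$.

Thus for $L\ge3$ formula \eqref{main} and its parity conjugate give the entire $\ln^{L-1}\mu^2$ term of four-graviton scattering.

\section{Positivity of the mixing matrix}\label{sec:positivity}

It remains to show that the recursion \eqref{recursion} does not terminate. This is not automatic, because $K$ has a kernel. For example, $K(75q^3-956r^2)=0$ by appendix \ref{app:low}. We prove that for every $k=2a+3b\ge2$
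\begin{align}\label{positive}
K(q^ar^b)=\sum_{2a'+3b'=k+1}K^{ab}_{a'b'}\;q^{a'}r^{b'}~,\qquad K^{ab}_{a'b'}>0\ \text{ for all } a',b'\ge0 \text{ in the sum}.
\end{align}

Introduce $y=tu/s^2$, so that $r=s^3y$, $q=s^2(1-y)$ and $\cos^2\theta=1-4y$. The operator $H$ acts on polynomials in $y$ without raising their degree. Put
\begin{align}
\varphi(y)=y^b(1-y)^a~,\qquad f=-H\varphi~,\qquad \deg f\le a+b~.
\end{align}
Then $q^ar^b=s^k\varphi(y)$, and
\begin{align}\label{trace}
K(q^ar^b)=\sum_x x^{k+1}f(r/x^3)~,
\end{align}
where $x=s,t,u$ are the three roots of $x^3-qx-r=0$. The proof has two steps. We first write each matrix element as a positive combination of Taylor coefficients of $f$, and then show that these coefficients are positive.

\paragraph{The sum over channels.}
Set $r=1$ in \eqref{trace}. Then $K^{ab}_{a'b'}$ is the residue at $q=0$ of the right-hand side multiplied by $dq/q^{a'+1}$. For small $q$ the three roots are simple and close to the cube roots of unity. On each branch $y=x^{-3}$ is a local coordinate, and $q=0$ corresponds to $y=1$. From $q=x^2(1-y)$ and $k+1=2a'+3b'$ we get
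\begin{align}
\frac{dq}{q}=-\frac{2+y}{3y(1-y)}\,dy~,\qquad \frac{x^{k+1}}{q^{a'}}=\frac{1}{y^{b'}(1-y)^{a'}}~.
\end{align}
The three branches give the same residue, so
\begin{align}\label{residue}
K^{ab}_{a'b'}=-\Res_{y=1}\,\omega~,\qquad \omega=\frac{(2+y)\,f(y)}{y^{b'+1}(1-y)^{a'+1}}\,dy~.
\end{align}

The equation $2(a'-a)+3(b'-b)=1$ implies that $a'=a-1-3m$ and $b'=b+1+2m$ for some integer $m$. There are two cases.

If $m\ge0$, then $a'<a$. The substitution $y=1-v$ in \eqref{residue} gives
\begin{align}\label{case1}
K^{ab}_{a'b'}=[v^{a'}]\ \frac{3-v}{(1-v)^{b'+1}}\,f(1-v)~.
\end{align}

If $m\le-1$, then $b'<b$ and $a'+b'=a+b-m\ge\deg f+1$. Hence $\omega=O(y^{-2})\,dy$ at infinity, and its residues at $0$ and $1$ add up to zero. This gives
\begin{align}\label{case2}
K^{ab}_{a'b'}=[v^{b'}]\ \frac{2+v}{(1-v)^{a'+1}}\,f(v)~.
\end{align}

The prefactors in \eqref{case1} and \eqref{case2} have strictly positive Taylor coefficients. For the first one this follows from $(3-v)/(1-v)=3+2v+2v^2+\cdots$. It is therefore enough to prove that
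\begin{align}\label{jets}
[v^j]\,f(1-v)>0\quad(0\le j<a)~,\qquad [v^j]\,f(v)>0\quad(0\le j<b)~.
\end{align}

\paragraph{The Taylor coefficients.}
Write $\varphi[y,y']=(\varphi(y)-\varphi(y'))/(y-y')$ for the divided difference. Appendix \ref{app:H} proves the identity
\begin{align}\label{Hy}
H\varphi(y)=\frac12\int_0^y\varphi[y,y']\,dy'+\Big(y-\frac14\Big)\int_0^1\varphi\Big[y,\ \frac14+\tau^2\Big(y-\frac14\Big)\Big]\,d\tau~.
\end{align}
We treat both parts of \eqref{jets} together, with the notation
\begin{align*}
\text{first part:}&\quad y=1-v~,\quad \rho=\tfrac34~,\quad n=a~,\quad \delta=1~;\\
\text{second part:}&\quad y=v~,\qquad\ \ \rho=\tfrac14~,\quad n=b~,\quad \delta=0~.
\end{align*}
We may assume $n\ge1$. In both cases $\psi(v)=\varphi(y)$ is positive for $0<v<1$ and has a zero of order $n$ at $v=0$. For small $v$, the substitution $\xi=\tau\sqrt{\rho-v}$ turns \eqref{Hy} into
\begin{align}\label{fv}
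f(y)=\frac12\int_v^{\delta}\psi[v,v']\,dv'+\sqrt{\rho-v}\int_0^{\sqrt{\rho-v}}\psi[v,\rho-\xi^2]\,d\xi~.
\end{align}

Every monomial of the polynomial $\psi[v,v']$ has total degree at least $n-1$. Setting $v=0$ in the limits of integration changes each domain by an interval of length $O(v)$, on which the integrand is $O(v^{n-1})$. This changes $f$ only by $O(v^n)$. Moreover $\psi(v)=O(v^n)$, so for $v'>0$ the Taylor coefficients of $\psi[v,v']$ of order $j<n$ in $v$ are those of $\psi(v')/(v'-v)$. For $j<n$ we conclude that
\begin{align}\label{coeff}
[v^j]\,f(y)=\frac12\int_0^\delta\frac{\psi(v')}{v'^{\,j+1}}\,dv'
+\int_0^{\sqrt\rho}\psi(\rho-\xi^2)\ [v^j]\,\frac{\sqrt{\rho-v}}{\rho-\xi^2-v}\ d\xi~.
\end{align}
Both integrals converge, since $\psi$ has a zero of order $n\ge j+1$. The first is non-negative. In the second we use
\begin{align}
\frac{\sqrt{\rho-v}}{\rho-\xi^2-v}=\frac{1}{\sqrt{\rho-v}}\left(1+\frac{\xi^2}{\rho-\xi^2-v}\right).
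\end{align}
For $0<\xi<\sqrt\rho$ both factors on the right have strictly positive Taylor coefficients in $v$. The second integral in \eqref{coeff} is therefore strictly positive. This proves \eqref{jets} and hence \eqref{positive}.

Now $Q_2=r$, and none of the spaces $V_k$ with $k\ge2$ is zero. By \eqref{recursion}, \eqref{positive} and induction on $L$, every coefficient of every $Q_L$ is strictly positive. This is statement \eqref{main2}.

Thus $a_L\ne0$ for all $L\ge2$, and pure GR needs a new counterterm at each of these orders. The vectors $a_L$ do not depend on the initial couplings, so no choice of the higher curvature terms in \eqref{action} avoids this.

\section{Gravity with matter}\label{sec:matter}

We now turn to GR minimally coupled to one massless real scalar, which is the example used in \cite{Latosh}, or to one Maxwell field. Both theories have a non-zero on-shell counterterm at one loop, and it is quartic in the matter field \cite{tHV,DvN}. The leading logarithm at $L$ loops is then $\ln^L\mu^2$, and it obeys a quadratic recursion of the type studied in \cite{KPV}. We show that if it is non-zero in some four-particle amplitude at $n\ge1$ loops, then the same holds at some order $L$ with
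\begin{align}\label{gap}
n<L\le2n+1~.
\end{align}
The argument uses the known fact that two insertions of contact interactions give a forward divergence of definite sign \cite{Moments,RGofGR}. Other contributions to gravitational running need not have this sign \cite{FRS}, so we look at an order where they are absent.

The first two inputs of section \ref{sec:RG} apply to these theories as well. The operators are even in the matter field, and their weights start at $w=1$. The induction that led to \eqref{leading} now gives
\begin{align}\label{matterRG}
g_w(\ell)=b_w\,\ell^{\,w}+O(\ell^{\,w-1})~,\qquad w\,b_w=\beta^{(1)}_w(b)~.
\end{align}
Let $N_w$ be the collection of four-particle tree amplitudes of weight $w$ evaluated at $g=b$, with $N_0$ those of the minimal theory. As in \eqref{FL}, $N_L$ is the coefficient of $\ln^L(s/\mu^2)$ at $L$ loops.

The couplings $b$ produce no new three-point amplitudes. The only candidates are a graviton--photon--photon amplitude of weight one and the $R^3$ amplitude of weight two. The former is absent because $b_1$ is quartic in the matter field. The latter is absent because $\beta_2^{(1)}$ is linear in $b_1$, and a one-loop graph with a quartic matter vertex must have external matter legs. So for $w\ge1$ the amplitudes $N_w$ are linear in $b_w$ and are polynomials of degree $2w+2$ in spinor products.

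Suppose that $N_n\ne0$ and that $N_w=0$ for $n<w\le2n$. Consider the one-loop amplitudes of weight $2n+1$ at $g=b$. Their cuts are products of $N_{w_1}$ and $N_{w_2}$ with $w_1+w_2=2n$, and only the term $w_1=w_2=n$ survives. The infrared subtraction is proportional to $N_{2n}$ and vanishes. Both factors of the cut are polynomials, so only bubbles occur. Let $B_x$ be the coefficient of $\ln(\mu^2/(-x))$. The one-loop part of $dF/d\ell=0$, together with \eqref{matterRG}, gives
\begin{align}\label{square}
(2n+1)\,N_{2n+1}=-\left(B_s+B_t+B_u\right).
\end{align}

Choose a pair of incoming particles of definite helicities for which $N_n$ is non-zero with some final state. Apply \eqref{square} to the elastic scattering of this pair at $t\to0$. The action with couplings $b$ is Hermitian, so the $s$-channel cut is a phase-space integral of $|N_n|^2$. Hence $B_s=C\,s^{2n+2}$ with $C>0$. By crossing, $B_u=C'u^{2n+2}$ with $C'\ge0$.

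In the $t$-channel cut, the spinors of the cut lines are a $U(2)$ rotation of those of the external pair with invariant $t$ \cite{CHW}. Every spinor product in the tree attached to this pair is then $O(|t|^{1/2})$, while the other tree stays bounded. Hence $B_t=O(|t|^{n+1})$. At $t=0$ we have $u=-s$, and
\begin{align}
N_{2n+1}\big|_{t=0}=-\frac{C+C'}{2n+1}\,s^{2n+2}\neq0~.
\end{align}

This proves \eqref{gap}. Since $N_1\ne0$, both theories have running four-particle contact couplings, and hence need counterterms, at infinitely many loop orders.

\section{Conclusion}\label{sec:conclusion}

We have shown that the ultraviolet logarithms of pure Einstein gravity do not stop at any loop order. In section \ref{sec:RG} the absence of a one-loop coupling reduced the leading logarithm to repeated one-loop mixing of the Goroff--Sagnotti term. In section \ref{sec:mixing} helicity conservation in the trees of GR reduced this mixing to the operator $K$. In section \ref{sec:positivity} we proved that all matrix elements of $K$ in the basis $q^ar^b$ are positive, which excludes cancellations. The result is the all-order formula \eqref{main}. Appendix \ref{app:conv} shows that the sum of these leading logarithms converges everywhere. In section \ref{sec:matter} we obtained counterterms at infinitely many orders for gravity with a scalar or a Maxwell field.

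The scope of these results is as follows. First, they rest on the standard perturbative framework stated in section \ref{sec:RG}. They concern the dependence on $\mu$, and not the values of minimally subtracted poles, which are affected by evanescent operators \cite{Bern15}. Second, we exhibit one new combination of operators at each order, and do not claim that every operator allowed by power counting is needed independently. Third, for the theories with matter we have not shown that every order occurs, and we make no statement about supergravity. Finally, an ultraviolet completion may fix all the couplings in terms of a few parameters, and nothing here excludes this. What is excluded is that the loop expansion of GR closes on finitely many counterterms.

\appendix
\appendixpage

\section{Integral representations of the operator $H$}\label{app:H}

We use a representation due to Tuck \cite{Tuck}. For a polynomial $p$ and $-1\le c\le1$,
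\begin{align}\label{Tuck}
Hp(c)=\frac12\int_{-1}^1\frac{p(c)-p(c')}{|c-c'|}\,dc'~.
\end{align}
To see this, note that the right-hand side is a symmetric operator on polynomials in $L^2[-1,1]$. It maps $c^J$ to $S_Jc^J$ plus terms of lower degree. Its eigenfunctions are therefore the Legendre polynomials, with eigenvalues $S_J$. Taking $p=P_J$ and $c=1$ gives the integral used in \eqref{harmonic}.

Let $p(c)=\varphi(y)$ with $y=(1-c^2)/4$, and let $0<c<1$. We combine the points $\pm c'$ using
\begin{align}
\frac1{|c-c'|}+\frac1{c+c'}=\frac{2\max(c,c')}{|c^2-c'^2|}~,\qquad p(c)-p(c')=\frac{c'^2-c^2}{4}\,\varphi[y,y']~,
\end{align}
where $c'>0$ and $y'=(1-c'^2)/4$. This gives
\begin{align}
H\varphi(y)=\frac14\int_c^1\varphi[y,y']\,c'\,dc'-\frac c4\int_0^c\varphi[y,y']\,dc'~.
\end{align}
Use $y'$ as the variable in the first integral, and put $c'=\tau c$ in the second. The result is \eqref{Hy} for $0<y<1/4$. Both sides are polynomials in $y$, so it holds for all $y$.

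\section{Coefficients at low orders}\label{app:low}

In terms of $y$ one has $P_2=1-6y$, $P_4=1-20y+70y^2$ and $P_6=1-42y+378y^2-924y^3$. Hence $H1=0$ and
\begin{align}
\begin{split}
Hy&=\tfrac32y-\tfrac14~,\qquad Hy^2=\tfrac{25}{12}y^2-\tfrac16y-\tfrac1{24}~,\\
Hy^3&=\tfrac{49}{20}y^3-\tfrac3{20}y^2-\tfrac1{40}y-\tfrac1{120}~.
\end{split}
\end{align}
Formulas \eqref{case1} and \eqref{case2} then give
\begin{align}
\begin{aligned}
Kq&=\tfrac{15}{4}\,r~,& Kr&=\tfrac12\,q^2~,& Kq^2&=\tfrac{49}{8}\,qr~,\\
K(qr)&=\tfrac5{12}\,q^3+\tfrac{15}{8}\,r^2~,& Kq^3&=\tfrac{239}{30}\,q^2r~,& Kr^2&=\tfrac58\,q^2r~.
\end{aligned}
\end{align}
Through six loops the polynomials in \eqref{main} are $Q_2=r$ and
\begin{align}
Q_3=\tfrac12\,q^2~,\quad Q_4=\tfrac{49}{16}\,qr~,\quad Q_5=\tfrac{245}{192}\,q^3+\tfrac{735}{128}\,r^2~,\quad Q_6=\tfrac{126763}{9216}\,q^2r~.
\end{align}
For example, the leading terms at three and four loops are
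\begin{align}
F^{(3)}_{++++}\simeq-\frac{G^4}{4\pi^2}\,\T^2q^2\,\ln^2\frac{\mu^2}{s}~,\qquad
F^{(4)}_{++++}\simeq-\frac{49\,G^5}{48\pi^3}\,\T^2qr\,\ln^3\frac{\mu^2}{s}~.
\end{align}

\section{Convergence of the leading logarithms}\label{app:conv}

Let $\|h\|$ be the maximum of $|h|$ on the real hexagon $s+t+u=0$, $|s|,|t|,|u|\le1$. Splitting the integral \eqref{Tuck} at $c'=c$ gives the polynomial identity
\begin{align}
H_sh=\frac12\int_0^1\frac{d\alpha}{\alpha}\Big[2h(s,t,u)&-h\big(s,(1-\alpha)t,u+\alpha t\big)\nonumber\\
&-h\big(s,t+\alpha u,(1-\alpha)u\big)\Big].
\end{align}
The shifted points stay in the hexagon. For $h\in V_k$, each shifted value is a polynomial in $\alpha$ of degree at most $k$, bounded by $\|h\|$ on $[0,1]$. By Markov's inequality its derivative is bounded by $2k^2\|h\|$. It therefore differs from $h(s,t,u)$ by at most $2\|h\|\min(1,k^2\alpha)$, and $\|H_sh\|\le2(1+2\ln k)\|h\|$.

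On the hexagon $|s|+|t|+|u|\le2$ and $\|r\|=1/4$, so
\begin{align}
\|Kh\|\le4(1+2\ln k)\,\|h\|~,\qquad \|Q_L\|\le\tfrac14\big[4(1+2\ln L)\big]^{L-2}~.
\end{align}
The factor $1/(L-1)!$ in \eqref{main} dominates this growth. At any physical angle, the leading logarithms therefore sum to $G^2s^2\,\T^2$ times an entire function of $Gs\ln(\mu^2/s)$.

\begin{thebibliography}{99}
\bibitem{tHV} G.~'t~Hooft and M.~Veltman, Ann. Inst. H. Poincar\'e A {\bf 20} (1974) 69.
\bibitem{GS} M.~H.~Goroff and A.~Sagnotti, Nucl. Phys. B {\bf 266} (1986) 709.
\bibitem{vdV} A.~E.~M.~van de Ven, Nucl. Phys. B {\bf 378} (1992) 309.
\bibitem{Deser} S.~Deser, \emph{Infinities in quantum gravities}, arXiv:gr-qc/9911073.
\bibitem{Latosh} B.~N.~Latosh, \emph{Basic problems of conservative approaches to a quantum theory of gravity} (in Russian), arXiv preprint, March 2020.
\bibitem{Bern15} Z.~Bern, C.~Cheung, H.-H.~Chi, S.~Davies, L.~Dixon and J.~Nohle, Phys. Rev. Lett. {\bf 115} (2015) 211301, arXiv:1507.06118.
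\bibitem{Bern17} Z.~Bern, H.-H.~Chi, L.~Dixon and A.~Edison, Phys. Rev. D {\bf 95} (2017) 046013, arXiv:1701.02422.
\bibitem{DJP} D.~C.~Dunbar, G.~R.~Jehu and W.~B.~Perkins, \emph{Two-loop gravity amplitudes from four dimensional unitarity}, arXiv:1701.02934.
\bibitem{Abreu} S.~Abreu et al., \emph{The two-loop four-graviton scattering amplitudes}, arXiv:2002.12374.
\bibitem{BFHP} P.~Baratella, C.~Fernandez, B.~von Harling and A.~Pomarol, \emph{Anomalous dimensions of effective theories from partial waves}, arXiv:2010.13809.
\bibitem{Weinberg79} S.~Weinberg, Physica A {\bf 96} (1979) 327.
\bibitem{Kazakov} D.~I.~Kazakov, Theor. Math. Phys. {\bf 75} (1988) 440.
\bibitem{BC} M.~B\"uchler and G.~Colangelo, Eur. Phys. J. C {\bf 32} (2003) 427, arXiv:hep-ph/0309049.
\bibitem{KPV} J.~Koschinski, M.~V.~Polyakov and A.~A.~Vladimirov, \emph{Leading infrared logarithms from unitarity, analyticity and crossing}, arXiv:1004.2197.
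\bibitem{Solodukhin} S.~N.~Solodukhin, \emph{Renormalization group equations and the recurrence pole relations in pure quantum gravity}, arXiv:2009.01042.
\bibitem{MSVV} D.~V.~Mysliaeva, K.~M.~Semenov-Tian-Shansky, D.~V.~Vasilev and A.~Vladimirov, \emph{Leading logarithms in the effective theory of gravity: corrections to the scalar mass}, arXiv:2609.38496.
\bibitem{Anselmi} D.~Anselmi, Class. Quant. Grav. {\bf 20} (2003) 2355, arXiv:hep-th/0212013.
\bibitem{Donoghue} J.~F.~Donoghue, Phys. Rev. D {\bf 50} (1994) 3874, arXiv:gr-qc/9405057.
\bibitem{GW} J.~Gomis and S.~Weinberg, Nucl. Phys. B {\bf 469} (1996) 473, arXiv:hep-th/9510087.
\bibitem{Barvinsky} A.~O.~Barvinsky, D.~Blas, M.~Herrero-Valea, S.~M.~Sibiryakov and C.~F.~Steinwachs, \emph{Renormalization of gauge theories in the background-field approach}, arXiv:1705.03480.
\bibitem{DG} M.~J.~Dugan and B.~Grinstein, Phys. Lett. B {\bf 256} (1991) 239.
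\bibitem{HN} S.~Herrlich and U.~Nierste, Nucl. Phys. B {\bf 455} (1995) 39, arXiv:hep-ph/9412375.
\bibitem{Weinberg65} S.~Weinberg, Phys. Rev. {\bf 140} (1965) B516.
\bibitem{NS} S.~G.~Naculich and H.~J.~Schnitzer, JHEP {\bf 05} (2011) 087, arXiv:1101.1524.
\bibitem{ASS} R.~Akhoury, R.~Saotome and G.~Sterman, Phys. Rev. D {\bf 84} (2011) 104040, arXiv:1109.0270.
\bibitem{BKZ} Z.~Bern, D.~Kosmopoulos and A.~Zhiboedov, \emph{Gravitational effective field theory islands, low-spin dominance, and the four-graviton amplitude}, arXiv:2103.12728.
\bibitem{BDDK} Z.~Bern, L.~J.~Dixon, D.~C.~Dunbar and D.~A.~Kosower, Nucl. Phys. B {\bf 435} (1995) 59, arXiv:hep-ph/9409265.
\bibitem{DN} D.~C.~Dunbar and P.~S.~Norridge, \emph{Infinities within graviton scattering amplitudes}, arXiv:hep-th/9512084.
\bibitem{DvN} S.~Deser and P.~van Nieuwenhuizen, Phys. Rev. D {\bf 10} (1974) 401.
\bibitem{Moments} B.~Bellazzini, J.~Elias Mir\'o, R.~Rattazzi, M.~Riembau and F.~Riva, \emph{Positive moments for scattering amplitudes}, arXiv:2011.00037.
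\bibitem{RGofGR} P.~Baratella, D.~Haslehner, M.~Ruhdorfer, J.~Serra and A.~Weiler, \emph{RG of GR from on-shell amplitudes}, arXiv:2109.06191.
\bibitem{FRS} J.~Fernandez, M.~Ruhdorfer and J.~Serra, \emph{Negative running of gravitational positivity}, arXiv:2603.15755.
\bibitem{CHW} S.~Caron-Huot and M.~Wilhelm, \emph{Renormalization group coefficients and the S-matrix}, arXiv:1607.06448.
\bibitem{Tuck} E.~O.~Tuck, J. Fluid Mech. {\bf 18} (1964) 619.
\end{thebibliography}

\end{document}
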